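# On the Quantum Cachazo–Douglas–Seiberg–Witten Relation for Simple Lie Algebras

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

Let $\mathfrak g$ be a complex simple Lie algebra of rank $\ell$. Let $G$ be its simply connected group, $K\subset G$ a maximal compact subgroup and $Z$ the center. Denote the simple roots by $\alpha_1,\dots,\alpha_\ell$ and the highest root by $\theta$, and scale the invariant form so that $\langle\theta,\theta\rangle=2$. Write $\theta^\vee=\sum a_i\alpha_i^\vee$ and $a_0=1$. Set
$$h:=\sum_{i=0}^{\ell}a_i,\qquad \gamma:=\prod_{i=1}^{\ell}\Bigl(\tfrac12\,a_i\langle\alpha_i,\alpha_i\rangle\Bigr)^{-a_i}.$$
Thus $h$ is the dual Coxeter number. The values of $\gamma$ are:

| $A_\ell$ | $B_\ell$ | $C_\ell$ | $D_\ell$ | $G_2$ | $F_4$ | $E_6$ | $E_7$ | $E_8$ |
|---|---|---|---|---|---|---|---|---|
| $1$ | $2^{5-2\ell}$ | $2^{\ell-1}$ | $2^{6-2\ell}$ | $3/4$ | $1/54$ | $2^{-6}3^{-3}$ | $2^{-14}3^{-6}$ | $2^{-26}3^{-12}5^{-5}$ |

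Let $S\in\wedge^2(\mathfrak g\oplus\mathfrak g)$ be the invariant corresponding to the alternating form
$$S(u,u')=\langle u_1,u_2'\rangle-\langle u_2,u_1'\rangle .$$
The classical chiral ring of $\mathcal N=1$ super Yang–Mills theory is the ring of invariants in the quotient of $\wedge(\mathfrak g\oplus\mathfrak g)$ by the three copies of $\mathfrak g$ that the bracket defines in degree two. Cachazo, Douglas, Seiberg and Witten conjectured that it is $\mathbb C[S]/(S^h)$. See [CDSW], [W1] for the classical types and [EK] for $G_2$. Kumar [K] proved for all $\mathfrak g$ that $S$ generates the ring.

That conjecture is the case $q=0$ of the relation which carries the physics:
$$S^h=\gamma q,$$
where $q$ counts instantons. The $h$ roots of this equation are the vacua of the theory, and the value of $S$ at a root is the *gaugino condensate*. The constant $\gamma$ was predicted for all groups by Davies, Hollowood and Khoze [DHK, Table 1], by a semiclassical argument with monopoles. Our aim is to prove this relation, with this constant, for the instanton integrals on every flat four-torus and in every instanton number.

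Any oriented flat four-torus can be written as $X=\mathbb C^2/\Gamma$, with metric $|dz|^2+|dw|^2$, so that $\Gamma$ meets the line $w=0$ in a lattice. Let $V$ be its volume. Let $M_k$ be the moduli space of anti-self-dual $K$-connections of charge $k$ on $X$ with stabilizer $Z$. It is a hyperkähler manifold, in general incomplete, of complex dimension $2n$, where
$$n:=hk .$$
Its tangent vectors are the harmonic forms $u=u_1d\bar z+u_2d\bar w$ with values in the adjoint bundle, that is, the gaugino zero modes. We use $(2\pi)^{-2}$ times the $L^2$ metric:
$$\|u\|^2=\pi^{-2}\int_X|u_1|^2+|u_2|^2 .$$
Here $|v|^2=\langle v,v^*\rangle$, and $v\mapsto -v^*$ is the conjugation fixing $\operatorname{Lie}K$. Evaluation at $x\in X$ turns $S$ into a $(2,0)$-form on $M_k$:
$$S(x)(u,u'):=\pi^{-2}S\bigl(u(x),u'(x)\bigr),\qquad \Omega:=\int_XS(x)\,dx .$$
The form $\Omega$ is the holomorphic symplectic form. The $n$-point function of $S$ is
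$$I_k(x_1,\dots,x_n):=\frac1{|Z|}\int_{M_k}\frac{S(x_1)\wedge\dots\wedge S(x_n)}{\Omega^n/n!}\;d\mathrm{vol}.$$

**1.1 Theorem.** *Let $k\ge1$, and assume $k\geq 2$ if $\mathfrak g$ is of type $A$ or $C$. For every flat torus $X$ the following hold.*

*(i)* $\displaystyle \mathrm{vol}(M_k)=|Z|\;h\,\gamma^k\,\frac{V^{hk}}{(hk)!}.$

*(ii) For almost all $(x_1,\dots,x_n)\in X^n$, the integral $I_k$ converges absolutely and*
$$I_k(x_1,\dots,x_n)=h\,\gamma^k .$$

The restriction on $k$ is necessary. There is no $SU(N)$-instanton of charge one on $X$ [BvB], and hence none for $Sp(\ell)\subset SU(2\ell)$.

To read off the ring, fix $q\neq0$. Define the correlator $\tau(S^m)$ to be $q^kI_k$ if $m=hk$, and $0$ if $h\nmid m$. The theorem says that
$$\tau(S^m)=\sum_{y^h=\gamma q}y^m\qquad (m>h).$$
Hence the polynomials $f$ with $\tau(fS^m)=0$ for all large $m$ form the ideal $(S^h-\gamma q)$. In other words, *the quantum chiral ring defined by the instanton integrals is $\mathbb C[S]/(S^h-\gamma q)$, and each vacuum occurs with weight one.* This is a statement about finite dimensional integrals. We do not construct the quantum field theory, and we neither use nor prove the classical conjecture.

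On $\mathbb R^4$ the analogous one-instanton integral is known to give a different constant, $4/5$ in place of $1$ for $SU(2)$; see [DHK, §1] for the history of this puzzle. The closest work on the torus is that of Anber and Poppitz [AP]. They treat $SU(N)$ with 't Hooft flux and fractional charge less than one, by expanding around constant curvature solutions. The shape of (i), a coefficient of $\sum_y e^{Vy}$, is the one expected from Witten's study of Kähler surfaces [W2]. For $SU(N)$ and projective $X$, the number in (i) agrees with the Fujiki constant of generalized Kummer varieties (cf. [Y], [PR]), and we regard that case of (i) as essentially known. O'Grady [O] treated vector bundles on K3 surfaces in this way. These arguments use moduli of sheaves and do not apply to a general group.

Our proof rests on Theorem 2.2. We view $X$ as an elliptic fibration over an elliptic curve $B$. Restricting a bundle to the fibers gives a quasimap from $B$ to Looijenga's weighted projective space $\mathbb P(a_0,\dots,a_\ell)$. Up to sets of measure zero, this fibers $M_k$ in Lagrangian tori over the space of quasimaps. The base contributes $h\prod a_i^{-a_ik}$ to the volume. The fibers contribute $|Z|$ and the root lengths. For (ii), we show that the ends of the moduli space have capacity zero, so that Stokes' theorem applies to the forms $S(x)$.

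The spectral description of bundles is due to Friedman–Morgan–Witten [FMW1] and Donagi–Gaitsgory [DG]. Friedman and Morgan [FM] used such fibrations to compute $SU(2)$ Donaldson invariants. Lemma 2.5 adapts ideas of Mumford [M] and Ginzburg [Gi], and the cutoff argument goes back to Gaffney [Ga].

## 2 A spectral model for $M_k$

### 2.1 Notation and Preliminaries

Let $T\subset G$ be a maximal torus, with Lie algebra $\mathfrak h$ and Weyl group $W$. Let $\Lambda$ be the coroot lattice and $\Lambda^*$ the weight lattice. The form embeds $\Lambda$ in $\Lambda^*$.

The coordinate $w$ defines a principal bundle $p:X\to B$ whose fiber is an elliptic curve $E$. Let $v_E,v_B$ be the areas, so that $V=v_Ev_B$. Put $\sigma=dz\wedge dw$.

Call $X$ *generic* if every holomorphic line bundle on $X$ has degree zero on $E$. Generic tori are dense. Indeed, let $c$ be an integral class of nonzero degree on $E$. Then $\int c\wedge\sigma=0$ is a nontrivial affine condition on the $z$-coordinates of two generators of $\Gamma$ complementary to the lattice of $E$.

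**(a) Bundles on $X$.** A *bundle* is a holomorphic principal $G$-bundle $P$. Its charge $k$ is determined by $\chi(\operatorname{ad}P)=-2hk$. If $H^0(\operatorname{ad}P)=0$, then $H^2(\operatorname{ad}P)=0$, so the Kuranishi space of $P$ is a ball of dimension $2n$. The formula for $\Omega$ makes sense on Dolbeault classes, where it is a multiple of Serre duality. It makes this ball symplectic.

The bundles of charge $k$ with automorphism group $Z$ form a complex manifold, possibly not Hausdorff. By the Kobayashi–Hitchin correspondence [AB], [LT], $M_k$ is its open subset of stable bundles. Stability means that for each reduction to a maximal parabolic subgroup outside a finite set, the corresponding subsheaf $\mathfrak p\subset\operatorname{ad}P$ has negative degree.

The map $(u_1,u_2)\mapsto(-u_2^*,u_1^*)$ preserves harmonic forms and converts $\Omega$ into the Hermitian product. So $d\mathrm{vol}$ is the Liouville measure of $\Omega$, that is, Lebesgue measure in a Darboux basis. The Liouville measure is defined at unstable bundles as well.

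**(b) Bundles on $E$.** Let $\mathcal E=\operatorname{Pic}^0(E)\otimes\Lambda$ be the variety of $T$-bundles of degree zero. The operators $\bar\partial+\xi\,d\bar z$, $\xi\in\mathfrak h$, give local coordinates on it. Let $\mathcal Bun$ be the stack of $G$-bundles on $E$. We use the following results ([Lo], [BS], [FMW2]; for the form given here see [D]).

- The group $\operatorname{Pic}\mathcal Bun$ is infinite cyclic, with a generator $\mathcal D$ such that $\mathcal D^{2h}=\det R\Gamma(\operatorname{ad})^{-1}$.
- It induces a $W$-linearized line bundle $\Theta$ on $\mathcal E$, whose first Chern form is
$$\omega_{\mathcal E}=\frac{v_E}{\pi^2}\cdot\frac i2\langle d\xi,d\xi^*\rangle .$$
- There are isomorphisms of graded rings
$$\bigoplus_mH^0(\mathcal Bun,\mathcal D^m)=\bigoplus_mH^0(\mathcal E,\Theta^m)^W=\mathbb C[\vartheta_0,\dots,\vartheta_\ell],\qquad\deg\vartheta_i=a_i .$$
- The common zeros of the $\vartheta_i$ are exactly the unstable bundles.

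Translations of $E$ act on $\mathcal Bun$ and on $\mathcal D^{2h}$. The action lifts to $\mathcal D$, because the obstruction is a $\mu_{2h}$-torsor on $E\times\mathcal Bun$ that is trivial on $0\times\mathcal Bun$ and on $E\times\{\text{trivial bundle}\}$. Being compact and connected, $E$ fixes the $\vartheta_i$.

**(c) Local structure.** Let $\hat{\mathcal E}$ be the complement of the zero section in $\Theta^{-1}$. By (b), the map $\vartheta:\hat{\mathcal E}\to\mathbb C^{\ell+1}\setminus0$ is the quotient by $W$. As the quotient is smooth, stabilizers are generated by reflections. A reflection $s_\alpha$ fixes $t\in\mathcal E$ exactly when $\alpha(t)=0$, since $\alpha^\vee$ is primitive in $\Lambda$. It then lifts to an $SL_2$ of automorphisms of the bundle, so it acts trivially on $\Theta_t$. Thus, for $\hat t$ over $t$,
$$W_{\hat t}=\langle s_\alpha:\alpha(t)=0\rangle. \tag{1}$$

Let $H\supset T$ be the connected reductive group with roots $\{\alpha:\alpha(t)=0\}$. Near the class of $t$, the analytic stack of semistable bundles is presented by the operators $\bar\partial_t+\xi\,d\bar z$, where $\xi\in\operatorname{Lie}H$ has small semisimple part, modulo the automorphisms of the flat bundle $\bar\partial_t$ (cf. [FMW2], [LN]). By (1), the automorphisms acting trivially on $\mathcal D$ form the group $H$. So, near $\hat t$, bundles with a trivialization of $\mathcal D$ form the stack $[\{\xi\}/H]\times(\text{disc})$, and $\vartheta$ is the adjoint quotient on the first factor.

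Let $\Delta\subset\mathbb C^{\ell+1}\setminus0$ be the image of the locus where some root vanishes. Let $\Delta'$ be the image of the locus where two positive roots vanish. Then $\Delta\setminus\Delta'$ is a smooth hypersurface, and $\Delta'\cup0$ has codimension at least two.

**(d) Quasimaps.** A *quasimap* of degree $k$ is a line bundle $\mathcal N\in\operatorname{Pic}^k(B)$ with sections $s=(s_i)$, $s_i\in H^0(\mathcal N^{a_i})$, not all zero. Their isomorphism classes form a weighted projective bundle $\mathcal Q$ over $\operatorname{Pic}^k(B)$. It is irreducible of dimension $\sum a_ik=n$.

Let $P$ be a bundle of charge $k$ on $X$ which is semistable on some fiber. Pulling back $\mathcal D$ and the $\vartheta_i$ gives a quasimap $\Phi(P)$, which varies holomorphically in families. Its degree is $k$, because $\deg\det Rp_*\operatorname{ad}P=-2hk$.

Call $s$ *good* if $s_0\not\equiv0$, if $s$ avoids $\Delta'\cup0$, and if $s$ is transverse to $\Delta$. Good quasimaps have no automorphisms and form a smooth Zariski open subset $U\subset\mathcal Q$. For $s\in U$, pulling back $\vartheta$ gives a smooth $W$-cover $\tilde B\to B$, whose local monodromies are reflections. It comes with an equivariant map $\tilde s:\tilde B\to\mathcal E$ such that $\tilde s^*\Theta$ is the pullback of $\mathcal N$.

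Let $\mathcal J$ and $\mathfrak j$ be the sheaves on $B$ of $W$-equivariant holomorphic maps from $\tilde B$ to $T$ and to $\mathfrak h$. Put
$$F_s:=H^1(B,\mathfrak j)=H^1(\tilde B,\mathfrak h\otimes\mathcal O)^W .$$
Finally, let $M^\circ$ be the set of isomorphism classes of bundles $P$ with $\Phi(P)\in U$.

From now on $k$ is as in Theorem 1.1. The main result of this section is:

**2.2 Theorem.** *(i) Every bundle in $M^\circ$ has automorphism group $Z$. The map $\Phi:M^\circ\to U$ is a surjective submersion with Lagrangian fibers. The fiber over $s$ is a torsor under the compact torus $F_s/L$, where $L$ is the lattice of Lemma 2.4.*

*(ii) If $X$ is generic, then $M^\circ$ is an open subset of $M_k$ whose complement has measure zero.*

*(iii) For any $X$, almost every point of $M^\circ$ lies in $M_k$.*

Four lemmas are needed for the proof.

**2.3 Lemma.** *The set $U$ is nonempty, and $\tilde B$ is connected for every $s\in U$.*

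*Proof.* Fix $\mathcal N$ and a point $b_0\in B$. If $k=1$, choose $b_0$ so that $\mathcal N=\mathcal O(b_0)$. We claim that a general $s$ has $s(b_0)\notin\Delta\cup0$.

For $k\ge2$ this is clear, since evaluation at $b_0$ is onto. For $k=1$, the image of the evaluation is the subspace where the coordinates of weight one vanish. It suffices to find $t\in\mathcal E$ which is killed by no root and is fixed by some $g\ne1$ in $W$. For then (1) of 2.1 gives $g\hat t=\zeta\hat t$ with $\zeta\ne1$, so the invariants of weight one vanish at $\hat t$.

In types $G_2$, $B_3$, $D_4$, take $g=-1$ and a point of order two, that is, a homomorphism $t:\Lambda^*\to\mathbb F_2^2$.

- For $G_2$, take reduction modulo $2$.
- For $B_3$, send the standard vectors $e_1,e_2,e_3$ to the three nonzero elements.
- For $D_4$, send $e_1,\dots,e_4$ to the four elements.

In the last two cases the images sum to zero, so $t$ extends to $\Lambda^*$. In each case no root is killed. Every type other than $A$ and $C$ has a Levi subgroup of one of these three types. Add to its point $t$ a general point of the subtorus of $\mathcal E$ belonging to the center of that Levi subgroup. This proves the claim.

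Evaluation at each $b\neq b_0$ is onto. By Sard's theorem a general $s$ is therefore good.

Fix a general value $s(b_0)$, and let $A$ be the affine space of sections with this value. Let $A^\circ\subset A$ be its good part. The curves $\tilde B$ form a proper submersion over $A^\circ$, and a fixed point over $b_0$ gives a section of it. Evaluation of $A$ at $b$ is onto for all but finitely many $b$. So a dense open subset of the total space is open in a bundle over an open subset of $B\times\mathcal E$, with fibers $\mathbb C^*\times(\text{affine space})$. The total space is therefore connected. A proper submersion with connected total space and a section has connected fibers. As $U$ is connected, the lemma follows. ∎

Fix $s\in U$. Let $\Sigma$ be $B$ minus small discs around the branch points $b_1,\dots,b_N$. By Lemma 2.3 the monodromy $\pi_1(\Sigma)\to W$ is onto. Take the standard presentation of $\pi_1(\Sigma)$, with $2+N$ generators and one relation, and let the loop around $b_j$ act by $s_{\beta_j}$. The cochain complexes of $\Sigma$ with coefficients in $\Lambda$ and $\Lambda^*$ contain the subcomplexes
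$$C:\ \Lambda\to\Lambda^2\oplus\bigoplus_j\mathbb Z\beta_j^\vee\to\Lambda,\qquad C':\ \Lambda^*\to(\Lambda^*)^2\oplus\bigoplus_j\mathbb Z\beta_j\to\Lambda^* .$$
Let $L$ and $L'$ be their first cohomology groups modulo torsion. Then $L$ is a lattice in $H^1(\tilde B,\Lambda\otimes\mathbb R)^W$. We embed it in $F_s$ by $x\mapsto2\pi i\,x^{0,1}$.

**2.4 Lemma.** *We have $H^2(C)=0$. The intersection form $\frac1{|W|}\int_{\tilde B}\langle x\wedge x'\rangle$ on $L$ has Pfaffian*
$$\pm|Z|\prod_{i=1}^\ell\bigl(2/\langle\alpha_i,\alpha_i\rangle\bigr)^{a_ik}.$$

*Proof.* We first count branch points. The sum of $\alpha\otimes\alpha$ over the positive roots of one length is $d\langle\ ,\ \rangle$ for some $d>0$. The ramification points belonging to $\alpha$ are the zeros of $\alpha\circ\tilde s$, and these zeros are simple. So there are $d\deg\tilde s^*\Theta=d|W|k$ ramification points of that length, and $2dk$ branch points. In particular, every root is conjugate to some $\beta_j$.

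If there are two lengths, then $\alpha(\theta^\vee)\in\{0,1\}$ for short $\alpha>0$. Also, half the sum of the short positive roots is the sum of the fundamental weights attached to the short simple roots. Evaluating on $\theta^\vee$ gives $d=\sum_{\alpha_i\text{ short}}a_i$ for the short roots. Consequently, in all types,
$$m:=\prod_j\frac2{\langle\beta_j,\beta_j\rangle}=\prod_i\Bigl(\frac2{\langle\alpha_i,\alpha_i\rangle}\Bigr)^{2a_ik}.$$

The group $H^1(C)$ consists of the classes in $H^1(\Sigma,\Lambda)$ that are torsion on $\partial\Sigma$. The group $H^1(C')$ consists of the classes in $H^1(\Sigma,\Lambda^*)$ that vanish on $\partial\Sigma$, because $(s_\beta-1)\Lambda^*=\mathbb Z\beta$. By Lefschetz duality, $L'$ is the dual lattice of $L$. So the square of the Pfaffian is $[L':L]$.

The quotient $C'/C$ consists of finite groups of orders $e$, $e^2m$, $e$, where $e=[\Lambda^*:\Lambda]$. Both $H^0(C)$ and $H^0(C')$ vanish. The long exact sequence gives
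$$[L':L]=m\cdot\frac{|H^1(C)_{\rm tor}|\;|H^2(C')|}{|H^1(C')_{\rm tor}|\;|H^2(C)|}. \tag{1}$$

The group $H^2(C)$ is the cokernel of $H^1(\Sigma,\Lambda)\to\bigoplus_j\Lambda/\mathbb Z\beta_j^\vee$. Since $H^2(\Sigma,\partial\Sigma;\Lambda)$ is the group of $W$-coinvariants, this cokernel is $\Lambda$ modulo all coroots, which is $0$. In the same way $H^2(C')$ is $\Lambda^*$ modulo all roots, which has order $|Z|$.

A torsion class is the coboundary of a rational vector $\mu$. In $C$, the condition on $\mu$ is $(g-1)\mu\in\Lambda$ for all $g\in W$, which says that $\mu$ is a coweight. So $|H^1(C)_{\rm tor}|=|Z|$. In $C'$, the conditions are $(g-1)\mu\in\Lambda^*$ and $\mu(\beta_j^\vee)\in\mathbb Z$. They force $\mu\in\Lambda^*$, so $H^1(C')_{\rm tor}=0$. By (1), $[L':L]=m|Z|^2$. ∎

**2.5 Lemma.** *Let $P$ have charge $k$, be semistable on some fiber, and satisfy $H^0(\operatorname{ad}P)=0$. Then, outside a proper analytic subset, the members of its Kuranishi family lie in $M^\circ$.*

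*Proof.* We show that $\Omega$ vanishes on any submanifold $Y$ of the Kuranishi space on which $\Phi$ is constant. The general fiber of $\Phi$ then has dimension at most $n$. So $\Phi$ has generic rank $n=\dim\mathcal Q$, and $\Phi^{-1}(\mathcal Q\setminus U)$ is a proper analytic subset. It suffices to prove the vanishing on a dense subset of $Y$, so we may shrink $Y$ freely.

Let $\mathcal V$ be the adjoint bundle on $X\times Y$. Up to a nonzero constant,
$$\Omega|_Y=\mathrm{pr}_{Y*}\bigl(\mathrm{ch}_2(\mathcal V)\wedge\sigma\bigr). \tag{1}$$
Indeed, for a Chern connection, only the square of the Kodaira–Spencer component of the curvature contributes. The right side has type $(2,0)$, so it depends only on the Dolbeault class of $\mathrm{ch}_2$. Passing to a proper generically finite cover of $X\times Y$ multiplies it by the degree.

Choose a finite cover $B_1\to B$ on which the map to $\mathcal E/W$ lifts to $\mathcal E$. Put $X_1=X\times_BB_1$. Let $B_1^\circ\subset B_1$ be the cofinite set where the quasimap is nonzero. Over $B_1^\circ\times Y$, the bundle $\mathcal V$ is semistable on the fibers, and its Jordan–Hölder factors do not depend on the point of $Y$. These factors are the restrictions of line bundles $\mathcal L_1,\mathcal L_2,\dots$ on $X_1$, since the obstruction lies in $H^2(B_1,\mathcal O^*)=0$.

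The direct image of $\mathcal V\otimes\mathcal L_1^{-1}$ on $B_1\times Y$ has positive rank. So, after shrinking $Y$, there is a nonzero map $\mathcal L_1\otimes\mathcal N_1\to\mathcal V$, with $\mathcal N_1$ pulled back from $B_1\times Y$. On each semistable fiber this map is either zero or nowhere zero. Its divisor of zeros is therefore pulled back from $B_1\times Y$, and we absorb it in $\mathcal N_1$. The remaining zeros over $B_1^\circ$ lie over a subset of codimension at least two in $B_1\times Y$. We remove them by shrinking $Y$. The quotient sheaf is torsion free, and over $B_1^\circ$ it is locally free and semistable on the fibers. We can thus repeat the construction.

We obtain a complete flag of subsheaves, which are subbundles over $B_1^\circ$. On a smooth modification of $X_1\times Y$, trivial over $B_1^\circ$, it becomes a flag of subbundles. The quotients are $\mathcal L_j\otimes\mathcal N_j\otimes\mathcal O(D_j)$, where the divisors $D_j$ lie over $B_1\setminus B_1^\circ$. Hence
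$$\mathrm{ch}_2(\mathcal V)=\tfrac12\sum_j\bigl(c_1(\mathcal L_j)+c_1(\mathcal N_j)+[D_j]\bigr)^2 .$$
Now $c_1(\mathcal L_j)\wedge\sigma=0$ by type, and $[D_j]\wedge\sigma=0$ because $dw$ vanishes on $D_j$. The form $c_1(\mathcal N_j)^2\wedge\sigma$ does not involve $d\bar z$, so its fiber integral is zero. Thus (1) vanishes. ∎

**2.6 Lemma.** *On any $X$ there is a bundle $P_0$ of charge $k$, with $H^0(\operatorname{ad}P_0)=0$, which has the following property. Outside a finite set, $\operatorname{ad}P_0$ has a complete flag whose quotients are restrictions of elements of $\operatorname{Pic}^0(X)$.*

*Proof.* Choose $\mathcal L\in\operatorname{Pic}^0(X)$ with $\mathcal L^2$ nontrivial, and let $\mathcal I$ be the ideal of $k$ points. As $H^2(\mathcal L^2)=0$, Serre's construction gives a locally free extension
$$0\to\mathcal L\to\mathcal F\to\mathcal L^{-1}\otimes\mathcal I\to0 .$$
It does not split, and there are no nonzero maps between its two ends. So $H^0(\operatorname{End}_0\mathcal F)=0$.

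Let $T'=(\ker\theta)^0$, with Lie algebra $\mathfrak h'$, and let $SL_2\subset G$ belong to $\theta$. Induce a bundle $P_1$ from $\mathcal F$ and a general flat $T'$-bundle along $SL_2\times T'\to G$. It has charge $k$. Decomposing by the weights $\nu$ of $T'$,
$$\operatorname{ad}P_1=\operatorname{End}_0\mathcal F\oplus(\mathfrak h'\otimes\mathcal O)\oplus\bigoplus_{\nu\ne0}\mathcal V_\nu .$$
Each $\mathcal V_\nu$ is a general flat line bundle tensored with a sum of copies of $\mathcal O$ and $\mathcal F$. So $H^0(\mathcal V_\nu)=H^2(\mathcal V_\nu)=0$, and $H^1(\mathcal V_\nu)\neq0$ whenever $\mathcal F$ occurs. The weights for which $\mathcal F$ occurs are the nonzero restrictions of the roots not orthogonal to $\theta$. They form a symmetric set which spans $\mathfrak h'^*$.

Order the weights by a general linear form, and put $\mathcal U=\bigoplus_{\nu>0}\mathcal V_\nu$. Choose a class $c_1\in H^1(\mathcal U)$ with a nonzero component in every nonzero $H^1(\mathcal V_\nu)$, $\nu>0$. Since $H^2(\mathcal U)=0$, there are integrable operators
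$$\bar\partial+\epsilon c_1+\epsilon^2c_2+\cdots$$
with $\mathcal U$-valued $c_j$. The sum can be taken finite, as $\mathcal U$ is nilpotent. The bracket with $c_1$ is injective on $H^0(\operatorname{ad}P_1)=\mathfrak h'$, so no section survives for small $\epsilon\ne0$. Let $P_0$ be such a deformation. It preserves the filtration by weights and its graded pieces, which gives the required flag. ∎

**2.7 Proof of Theorem 2.2.** (i) Fix $s\in U$, and consider bundles with quasimap $s$ over small open subsets of $B$. By 2.1(c), they are maps $\xi$ to $\operatorname{Lie}H$ with prescribed invariants, up to conjugation.

Away from the branch points, $H=T$. At a branch point, $H$ is the product of a torus with $GL_2$ or $SL_2$. By transversality, the determinant of the $\mathfrak{sl}_2$-part of $\xi$ is a local coordinate $y$ on $B$. So this part is nowhere zero, and it is conjugate to $\left(\begin{smallmatrix}0&-y\\1&0\end{smallmatrix}\right)$. Its centralizer in $GL_2(\mathcal O)$ is the unit group of $\mathcal O[\sqrt{-y}]$. Its centralizer in $SL_2(\mathcal O)$ is the group of units of norm one.

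Thus the bundles in question exist locally, are locally isomorphic, and have automorphism sheaf $\mathcal J$. The identification with $\mathcal J$ is canonical, since an unramified point of $\tilde B$ singles out a reduction to $T$. These bundles therefore form a $\mathcal J$-gerbe. A global one has automorphism group $H^0(\mathcal J)=T^W=Z$. Here the first equality uses Lemma 2.3, and the second uses that coroots are primitive.

Consider the two-term complex $\exp(2\pi i\,\cdot):\mathfrak j\to\mathcal J$. Away from the branch points it resolves the local system $\Lambda$. At $b_j$ its kernel is $\Lambda^{s_{\beta_j}}$. Its cokernel there is $\mathbb Z\beta_j^\vee/(s_{\beta_j}-1)\Lambda$, by the map $\exp(2\pi if)\mapsto s_{\beta_j}f-f$. Near $b_j$ it is thus computed by the subcomplex $\Lambda\to\mathbb Z\beta_j^\vee$ of the cochain complex of the boundary circle. Its hypercohomology is therefore $H^*(C)$. By Lemma 2.4,
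$$H^1(B,\mathcal J)=F_s/L,\qquad H^2(B,\mathcal J)=0 .$$
So $\Phi^{-1}(s)$ is nonempty and is a torsor under $F_s/L$. A $\mathfrak j$-valued form $\beta\,d\bar w$ acts by adding it to $\bar\partial$.

For $P\in\Phi^{-1}(s)$ we have $p_*\operatorname{ad}P=\mathfrak j$, and $h^0=\ell$ on every fiber. So $R^1p_*\operatorname{ad}P=\mathfrak j^*$ is locally free. The Leray sequence reads
$$0\to F_s\to H^1(X,\operatorname{ad}P)\to H^0(B,\mathfrak j^*)\to0 .$$
Its ends are dual, so each has dimension $n$.

For a tangent vector $u$, let $\dot\xi$ be the induced variation of $\tilde s$ at unramified points. It depends only on $d\Phi(u)$, and it represents the image of $u$ in $H^0(\mathfrak j^*)$. Hence $\ker d\Phi\subset F_s$. By dimension, equality holds and $\Phi$ is a submersion. The space $F_s$ is isotropic, because its elements have no $d\bar z$ component. Local sections of $\Phi$ identify $M^\circ$, locally over $U$, with the family of tori $F_s/L$. In particular $M^\circ$ is connected and $\Phi$ is proper.

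(ii) We first show, for any $X$, that
$$\text{no }P\in M^\circ\text{ has a proper parabolic reduction with }\mathfrak p\text{ of degree }0\text{ on }E. \tag{1}$$
The map $\tilde s$ is equivariant and nonconstant, and $\tilde B$ is connected. So no nonzero weight is constant on $\tilde B$. On a general fiber, $\operatorname{ad}P$ is therefore the sum of $\mathfrak h\otimes\mathcal O$ and of pairwise distinct nontrivial root line bundles. The nilradical of $\mathfrak p$ would also have degree zero, so it would be a sum of root line bundles. The set of these roots is constant on $\tilde B$, hence $W$-stable, hence symmetric. This is impossible for a nonzero nilradical, and (1) follows.

Let $X$ be generic. By (1), all bundles in $M^\circ$ are stable, so $M^\circ\subset M_k$. By Lemma 2.5, it remains to show that every bundle $P$ is semistable on some fiber.

Suppose not. Choose more than $\dim\mathfrak g$ elements $\mathcal L_i\in\operatorname{Pic}^0(X)$ with distinct restrictions to $E$. Each $p_*(\operatorname{ad}P\otimes\mathcal L_i^{-1})$ has positive rank. Let $\mathcal G\subset\operatorname{ad}P$ be the sum of the images of $\mathcal L_i\otimes p^*p_*(\operatorname{ad}P\otimes\mathcal L_i^{-1})$. On a general fiber, $\mathcal G$ has degree zero and is a quotient of a sum of line bundles of degree zero. So it is semistable. But every $\mathcal L_i|_E$ is one of its Jordan–Hölder factors, and its rank does not allow this.

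(iii) Consider the following condition on $P$:
$$\operatorname{Hom}(\mathcal L,\wedge^j\operatorname{ad}P)=0\quad\text{for all $j$ and all $\mathcal L$ with }c_1(\mathcal L)\ne0,\ \deg\mathcal L\ge0. \tag{2}$$
It holds for the bundle $P_0$ of Lemma 2.6. Indeed, by Hartogs' theorem a nonzero map would give a nonzero map from $\mathcal L$ to an element of $\operatorname{Pic}^0(X)$.

For fixed $j$ and $c_1(\mathcal L)$, failure of (2) is a closed analytic condition in families, because $\operatorname{Pic}^0(X)$ is compact. There are countably many such conditions. So (2) holds almost everywhere in the Kuranishi space of $P_0$. As $P_0$ is semistable on a general fiber, Lemma 2.5 shows that (2) holds at some point of $M^\circ$. Since $M^\circ$ is connected, (2) holds almost everywhere on $M^\circ$.

At such a point, a reduction with $\deg\mathfrak p\ge0$ would have $c_1(\mathfrak p)=0$, contrary to (1). So the bundle is stable. ∎

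## 3 Evaluation of the integrals

A tangent vector to $U$ gives a variation $\dot\xi$ of $\tilde s$. By the local form in 2.7, $\dot\xi$ has at most simple poles at the ramification points. So $\dot\xi\,dw$ is a $W$-invariant holomorphic $\mathfrak h$-valued one-form on $\tilde B$. By 2.7, this identifies $T_sU$ with the space of all such forms.

Represent elements of $F_s$ by antiholomorphic forms $\beta\,d\bar w$ on $\tilde B$. Define metrics on $U$ and on $F_s$ by
$$\|\dot\xi\|^2=\frac{v_E}{\pi^2}\int_B|\dot\xi|^2,\qquad\|\beta\|^2=\frac{v_E}{\pi^2}\int_B|\beta|^2 .$$
Let $\omega_U$ be the Kähler form of the first metric.

**3.1 Lemma.** *The Liouville measure on $M^\circ$ is the product of the Riemannian measure on $U$ and the flat measures on the fibers. Each fiber has volume*
$$v_E^n\,|Z|\prod_i\bigl(2/\langle\alpha_i,\alpha_i\rangle\bigr)^{a_ik}.$$

*Proof.* Integration over the fibers of $p$ gives
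$$\Omega(u,\beta\,d\bar w)=\frac{v_E}{\pi^2}\int_B\langle\dot\xi,\beta\rangle .$$
The right side is a multiple of Serre duality on $\tilde B$, so we may use antiholomorphic representatives. The two metrics are therefore dual under $\Omega$. Since $F_s$ is Lagrangian, this gives the first assertion.

For a harmonic real form $x$, we have $\|2\pi i\,x^{0,1}\|^2=v_E\int_B|x|^2$. So the Kähler form of $F_s$ is $v_E$ times the intersection form. Now apply Lemma 2.4. ∎

Let $\hat{\mathcal Q}\to\mathcal Q$ be a projective resolution which is an isomorphism over $U$. We write $dd^c=\frac i{2\pi}\partial\bar\partial$.

**3.2 Lemma.** *The form $\omega_U$ extends to a closed positive current on $\hat{\mathcal Q}$ with locally bounded potentials, and*
$$\int_U\omega_U^n=v_B^n\;h\prod_ia_i^{-a_ik}.$$

*Proof.* Let $\mathcal N$ now be the Poincaré bundle on $\operatorname{Pic}^k(B)\times B$, trivial over one point of $B$. Give it a metric with translation invariant curvature. It is flat on each $\operatorname{Pic}^k(B)\times\{b\}$.

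Let $\mathbb E_i$ be the direct image of $\mathcal N^{a_i}$ on $\operatorname{Pic}^k(B)$. It has rank $a_ik$. By Riemann–Roch it has degree $\frac12a_i^2c_1(\mathcal N)^2=-a_i^2$. The space $\mathcal Q$ is the quotient of $\bigoplus\mathbb E_i\setminus0$ by $\mathbb C^*$, acting with weights $a_i$.

Let $\eta=c_1(\mathcal O(1))\in H^2(\mathcal Q,\mathbb Q)$. The tautological section of $\bigoplus\mathbb E_i(a_i)$ vanishes nowhere, so the top Chern class of this bundle is zero. That is,
$$\eta^n=-\eta^{n-1}\sum_i c_1(\mathbb E_i)/a_i .$$
The integral of $\eta^{n-1}$ over a fiber of $\mathcal Q\to\operatorname{Pic}^k(B)$ is $\prod a_i^{-a_ik}$. Therefore
$$\int_{\mathcal Q}\eta^n=\Bigl(\sum_ia_i\Bigr)\prod_ia_i^{-a_ik}=h\prod_ia_i^{-a_ik}. \tag{1}$$

Give $\Theta$ a metric with first Chern form $\omega_{\mathcal E}$. The function $\log\|\cdot\|^2$ on $\hat{\mathcal E}$ is $W$-invariant. It descends to a plurisubharmonic function $\psi$ on $\mathbb C^{\ell+1}$, continuous away from $0$. By homogeneity, $\psi(v)-\log\max|v_i|^{2/a_i}$ is bounded. Using unit frames of $\mathcal N$, define on $\bigoplus\mathbb E_i\setminus0$
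$$\Psi(s)=\frac1{v_B}\int_B\psi(s(b)).$$
This function is plurisubharmonic, and $\Psi(\lambda\cdot s)=\Psi(s)+\log|\lambda|^2$. It is locally bounded, because $\int_B\log|s_i|$ is locally bounded near any nonzero section $s_i$. So $dd^c\Psi$ is a closed positive current in the class $\eta$ with locally bounded potentials.

Over $U$, we can write $\Psi$ as the integral of a smooth function along the smooth proper family of curves $\tilde B$, against the pullback of the area form of $B$. Differentiating under the integral gives $v_B\,dd^c\Psi=\omega_U$. The curvature of $\mathcal N$ does not contribute, since it vanishes on each $\operatorname{Pic}^k(B)\times\{b\}$.

By Bedford–Taylor [BT], the top power of a closed positive $(1,1)$-current with locally bounded potentials puts no mass on proper analytic subsets. Its total mass is the top self-intersection of its class. Thus (1) gives the formula. ∎

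**3.3 Proof of Theorem 1.1(i).** By Lemmas 3.1 and 3.2, the Liouville measure of $M^\circ$ is
$$\mathrm v(X):=|Z|\,h\gamma^k\,V^n/n!.$$
By Theorem 2.2, we have $\mathrm{vol}(M_k)=\mathrm v(X)$ for generic $X$, and $\mathrm{vol}(M_k)\ge\mathrm v(X)$ for every $X$.

For the reverse inequality, let the flat metric vary on a fixed smooth torus. Every point of $M_k$ is irreducible and unobstructed. By the implicit function theorem, the spaces $M_k$ are the fibers of a smooth submersion onto the space of flat metrics, and their metrics vary smoothly. A compact subset of one fiber can thus be moved into all nearby fibers with an arbitrarily small change of volume. So $\mathrm{vol}(M_k)$ is lower semicontinuous in the metric. Generic tori are dense, and hence $\mathrm{vol}(M_k)\le\mathrm v(X)$. ∎

**3.4 Lemma.** *Let $X$ be generic. There are compactly supported Lipschitz functions $\varphi_j:M_k\to[0,1]$ which tend to $1$ almost everywhere and satisfy $\int_{M_k}|d\varphi_j|^2\to0$.*

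*Proof.* We first construct such functions on $U$. Choose a Hermitian line bundle on $\hat{\mathcal Q}$ with positive Chern form $\omega'$, and a nonzero section $g$ that vanishes on $\hat{\mathcal Q}\setminus U$ and has $|g|\le1$. Put
$$\rho_j=\max(\log|g|^2,-2j),\qquad\varphi_j=\min(1,\,2+\rho_j/j).$$
Then $dd^c\rho_j+\omega'\ge0$. By Lemma 3.2 we may integrate by parts on $\hat{\mathcal Q}$:
$$\int d\varphi_j\wedge d^c\varphi_j\wedge\omega_U^{n-1}\le\frac1{j^2}\int(-\rho_j)(dd^c\rho_j+\omega')\wedge\omega_U^{n-1}\le\frac2j\int\omega'\wedge\omega_U^{n-1}.$$
So $\int_U|d\varphi_j|^2\to0$.

Pull $\varphi_j$ back to $M^\circ\subset M_k$. It has compact support because $\Phi$ is proper. The vector $\beta$ which is $\Omega$-dual to $\partial\varphi_j$ is vertical and is constant along each fiber. Up to fixed constants, its length in $M_k$ is $|d\varphi_j|_{M_k}$, and its flat length is $|d\varphi_j|_U$.

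Average the Kähler form of $M_k$, restricted to a fiber, over the translations of that fiber. This gives a flat Kähler form $\kappa$ in the same class. The mean of $|\beta|^2_{M_k}$ over the fiber is $|\beta|^2_\kappa$.

The classes of $\kappa$ and of the intersection form are both locally constant over $U$. Their mixed intersection numbers determine the eigenvalues of one form relative to the other. So these eigenvalues are constant on the connected space $U$. With Lemma 3.1 we get
$$\int_{M_k}|d\varphi_j|^2\le\mathrm{const}\cdot\int_U|d\varphi_j|^2\to0 .\qquad\blacksquare$$

**3.5 Proof of Theorem 1.1(ii).** Let $(u^j)$ be an orthonormal basis of a tangent space of $M_k$. Then $|S(x)|\le\mathrm{const}\sum_j|u^j(x)|^2$, so $\int_X|S(x)|\,dx$ is bounded by a constant depending only on $n$. By (i), the integrand of $I_k$ is absolutely integrable on $M_k\times X^n$. This proves absolute convergence almost everywhere.

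For $f\in C^\infty(X)$, put $S(f)=\int_Xf(x)S(x)\,dx$. This is a bounded form on $M_k$. Define $I_k(f_1,\dots,f_n)$ using $S(f_i)$ in place of $S(x_i)$. We must prove
$$I_k(f_1,\dots,f_n)=h\gamma^k\prod_i\int_Xf_i. \tag{1}$$
If all $f_i=1$, this is (i). So it suffices to show that the left side vanishes when $\int f_1=0$.

The universal adjoint bundle on $X\times M_k$ has a natural connection [DK, §5.2]. Its curvature has three components:

- along $X$, the curvature $F$ of the instanton;
- in the mixed directions, the tautological harmonic form;
- along $M_k$, a multiple of the Green operator applied to the contracted bracket of two tangent vectors.

Each component has type $(1,1)$. So the second Chern form $\mathbf c$ is closed of type $(2,2)$, and hence $\partial\mathbf c=0$. After scaling $\mathbf c$, a comparison of types gives
$$S(f)=\int_X\mathbf c\wedge f\sigma .$$
Since $\partial(f\sigma)=0$, we get $\partial S(f)=0$.

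If $\int f_1=0$, then $f_1\sigma=\partial\epsilon$ for a smooth $(1,0)$-form $\epsilon$ on $X$. Hence $S(f_1)=\pm\partial\delta$, where $\delta=\int_X\mathbf c\wedge\epsilon$. By type, $\delta(u)$ is a constant times $\int_X\langle F\wedge u\rangle\wedge\epsilon$. As $\|F\|^2_{L^2}=8\pi^2k$, the form $\delta$ is bounded on $M_k$. So
$$\zeta=\delta\wedge S(f_2)\wedge\dots\wedge S(f_n)\wedge\bar\Omega^n$$
is bounded, and $I_k(f_1,\dots,f_n)$ is a constant times $\int d\zeta$.

Let $X$ be generic. By Lemma 3.4 and the finiteness of the volume,
$$\int d\zeta=\lim_j\int\varphi_j\,d\zeta=-\lim_j\int d\varphi_j\wedge\zeta=0 .$$
This proves (1) for generic $X$.

Finally, the left side of (1) is continuous in the metric. Indeed, its integrand is continuous and locally uniformly bounded on the family of moduli spaces in 3.3. A compact subset of one fiber carries all but an arbitrarily small part of the volume. The total volume is continuous by (i), so the same is true of the corresponding subsets of nearby fibers. Since generic tori are dense, (1) holds for every $X$. ∎

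## 4 A Conjecture

A $K/Z$-bundle on $X$ has a 't Hooft flux in $H^2(X,Z)$ and a rational charge $k$. Define $M_k$ as before, dividing by the gauge transformations with values in $K$.

**4.1 Conjecture.** *Both formulas of Theorem 1.1 hold for every flux and every admissible charge $k\ge2$.*

This would say that all the flux sectors see the same $h$ vacua. For $SU(N)$, the predicted value of $|Z|\,I_k$ is $N^2$. The same factor appears in the computation of [AP] for charges less than one.
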